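\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\e}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corr}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Tangent cones for Yau's degenerate equation]{Non-unique and non-conical tangent cones for Yau's degenerate Monge--Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the tangent cone theory of singular K\"ahler--Einstein metrics fails once cone angles are allowed to exceed $2\pi$, by however little. In every dimension $n\ge5$ we give a flat abelian variety $(X,\omega_0)$ and a meromorphic function $f$ with the following property. For all small $\beta>0$, the Ricci-flat metric with volume form $c|f|^{2\beta}\omega_0^n$ has uncountably many tangent cones at the origin, and none of them is a metric cone. The proof rests on a general result. For small exponents of either sign along an arrangement of hypersurfaces, the change of the solution from one scale to the next follows an explicit flow of Hermitian matrices.
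\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\omega_0)$ be a compact K\"ahler manifold of dimension $n\ge2$. Yau's paper on the Calabi conjecture \cite{Y} also treats volume forms with zeros and poles, that is, equations of the form
\begin{equation}\label{yau}
(\omega_0+\ddbar\varphi)^n=c\prod_{j=1}^m|\sigma_j|^{2(\beta_j-1)}\,\omega_0^n .
\end{equation}
Here $\sigma_j$ is a section of a Hermitian line bundle defining a hypersurface $D_j$, and $c$ normalizes the volume. The number $2\pi\beta_j$ is called the cone angle along $D_j$. If the density lies in $L^p$ for some $p>1$, there is a continuous solution, unique up to a constant \cite{K1,K2}. The basic geometric problem is to describe $\omega=\omega_0+\ddbar\varphi$ near $D=\bigcup D_j$. A \emph{tangent cone} at a point $p$ of the metric completion of $(X\setminus D,\omega)$ is a pointed Gromov--Hausdorff limit of its rescalings at $p$ by factors tending to infinity.

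Much is known when all $\beta_j\le1$. For a smooth divisor, Donaldson's Schauder estimate \cite{D} leads to a precise description of $\omega$ (cf.\ \cite{JMR}). Guo and Song \cite{GS1} proved a sharp form of that estimate by a perturbation method. Normal crossings are treated in \cite{GP,GS2}, and multiple points of line arrangements in \cite{dBS,dBE}. In general $\omega$ defines a non-collapsed RCD space \cite{GSS}, so its tangent cones are metric cones \cite{DG}. Donaldson and Sun \cite{DS} proved that tangent cones of non-collapsed polarized K\"ahler--Einstein limits are unique (see \cite{Ka} for the conical case).

Guo and Song \cite{GS1} propose a regularity theory for singular canonical metrics, and they single out crossing divisors and cone angles greater than $2\pi$ as cases to be understood. If $\beta_j>1$, the Ricci current has negative mass on $D_j$, and comparison geometry is not available. One might still expect conical asymptotics when the angles are close to $2\pi$. Our main result shows that this is false.

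\begin{theorem}\label{main}
Let $n\ge5$, let $E$ be an elliptic curve and let $X=E^n$. There are a flat K\"ahler metric $\omega_0$ and a meromorphic function $f$ on $X$ such that the following holds for every sufficiently small $\beta>0$. Let $\omega=\omega_0+\ddbar\varphi$ solve
$$\omega^n=c\,|f|^{2\beta}\,\omega_0^n .$$
Then $\omega$ is a smooth Ricci-flat K\"ahler metric off the divisor of $f$, its metric completion is homeomorphic to $X$, and
\begin{enumerate}
\item there are uncountably many pairwise non-isometric pointed tangent cones at the origin;
\item no tangent cone at the origin is a metric cone.
\end{enumerate}
\end{theorem}

Non-unique tangent cones are known to occur under a lower Ricci bound \cite{CN}, also for K\"ahler metrics \cite{Ka,DZ}. In those examples the tangent cones are metric cones, and the oscillation is built into the Ricci tensor. In Theorem \ref{main} the data are algebraic, and the oscillation is produced by the equation itself. No cone metric can serve as an asymptotic model for these solutions.

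The example comes from a general description of \eqref{yau} for angles near $2\pi$. Assume that the $D_j$ are smooth and \emph{locally linear}. This means that every $p\in X$ is the center of a holomorphic chart in which the $D_j$ through $p$ are hyperplanes $\{\ell_j=0\}$. Simple normal crossings are a special case. Fix real numbers $b_1,\dots,b_m$ of arbitrary signs, and let $\omega_\e$ be the solution of \eqref{yau} with
$$\beta_j=1+\e b_j,\qquad 0<\e\ll1 .$$
For a Hermitian inner product $g$ on $\C^n$, put
\begin{equation}\label{V}
V(g)=-\sum_{j:\,p\in D_j}b_j\,\frac{\ell_j\otimes\overline{\ell_j}}{|\ell_j|_g^2}.
\end{equation}

\begin{theorem}\label{flow}
There are $\rho\in(0,1/10)$ and $C>0$, depending only on $n$ and the $b_j$, with the following property. Given $p\in X$ and a small $\delta>0$, there is $r_0>0$ such that for every sufficiently small $\e>0$ one can find an integer $k_0$ and inner products $g_k$, $k\ge k_0$, as follows. Put $r_k=\rho^kr_0$ and $\tau=2\e\log(1/\rho)$.
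\begin{enumerate}
\item On $\{|z|_{g_k}\le r_k\}$, the metric $\omega_\e$ has a potential which differs from $|z|_{g_k}^2$ by at most $C\e r_k^2$.
\item We have $|g_{k_0}-\omega_0(p)|_{\omega_0(p)}\le C\delta$, and for all $k\ge k_0$,
$$\big|g_{k+1}-g_k-\tau V(g_k)\big|_{g_k}\le C\e^2 .$$
\item If a linear isometry of $\omega_0(p)$ preserves $\omega_\e$ on $\{|z|_{\omega_0(p)}<r_0\}$, then it preserves every $g_k$.
\end{enumerate}
\end{theorem}

The field $V$ is the gradient of $U(g)=\sum b_j\log|\ell_j|_g^2$ on the symmetric space of inner products. If all $b_j<0$, then $-U$ is the convex Kempf--Ness function of the weighted arrangement. A gradient flow has no closed orbits. However, a tangent cone sees $g$ only modulo the linear maps preserving the hyperplanes, and these maps can change $U$ by a constant. We will exhibit weights of both signs for which the flow on the quotient oscillates forever.

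To pass from potentials to distances, one must rule out short cuts along the zeros of the volume form. We do this with a nonlinear version of the tangential and mixed derivative estimates of \cite{GS1}. It also gives the following estimate.

\begin{theorem}\label{holder}
Let $\kappa\in(0,1)$. For all sufficiently small $\e>0$, the metric $\omega_\e$ is smooth on $X\setminus D$, and its length distance $d_\e$ satisfies
$$C^{-1}d_{\omega_0}^{1/\kappa}\le d_\e\le C\,d_{\omega_0}^{\kappa}$$
for some $C>0$. In particular, its completion is homeomorphic to $X$.
\end{theorem}

The iteration in Section \ref{scales} belongs to the perturbation method of Caffarelli \cite{C} and X.-J. Wang \cite{W}, on which \cite{GS1} is also based. The closest earlier work is that of Cheng and Xu \cite{CX}, who iterate Savin's theorem for densities uniformly close to $1$. Here the density has zeros and poles, and we need the first order term in $\e$ at every scale. Section \ref{tang} contains the distance estimates, and Section \ref{example} the example.

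Our example has both zeros and poles, and its divisor does not have normal crossings. We do not decide whether non-uniqueness occurs without these features, or for $n\le4$.

\section{Estimates at all scales}\label{scales}

This section is devoted to Theorem \ref{flow}.

\subsection{Notations}

We write $B_r$ for the Euclidean ball of radius $r$ about $0\in\C^n$, $H(u)=(u_{i\bar j})$ for the complex Hessian, and $\Delta u=\sum u_{i\bar i}$. Lengths are measured by $|v|_\omega^2=\sum u_{i\bar j}v^i\overline{v^j}$. We fix $q=4n$. Unless stated otherwise, constants depend only on $n$ and the $b_j$. The letter $\eta$ denotes a positive exponent bounded by $C\delta$, which may change from line to line.

A complex affine function $a$ is \emph{normalized} if $\sup_{B_1}|a|=|a(0)|+|\partial a|=1$. Constant functions are allowed.

\begin{definition}
For $\delta\ge\e$, let $\cN(\delta)$ be the class of plurisubharmonic $u\in C(\overline{B_1})$ such that
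$$\det H(u)=e^{\e\psi+h},\qquad \psi=\sum_jb_j\log|a_j|^2,$$
where the $a_j$ are normalized affine functions, $h$ is smooth, and
$$\|u-|z|^2\|_{L^\infty(B_1)}\le\delta,\qquad \|h\|_{C^4(B_1)}\le\delta .$$
In this local setting $D=\bigcup\{a_j=0\}$ and $d_D=\min\{1,\dist(\cdot,D)\}$.
\end{definition}

The following facts are elementary and hold uniformly in the $a_j$.
\begin{itemize}
\item[(F1)] $\|\psi\|_{L^q(B_1)}\le C$, and $\|e^{\e\psi}-1\|_{L^2(B_1)}\le C\e$ for small $\e$.
\item[(F2)] If $a_j$ has no zero in $B_2$, then $1/3\le|a_j|\le1$ on $B_1$. Its term can then be moved into $h$, at the cost of replacing $\delta$ by $C\delta$.
\item[(F3)] If $u\in\cN(\delta)$ and $x\in B_{1/2}$, then $4u(x+\zeta/2)$ belongs to $\cN(C\delta)$ after subtracting an affine function.
\end{itemize}

\subsection{Three known estimates}

The first is the stability estimate that follows from Ko\l odziej's $L^\infty$ bound \cite{K1}. See \cite[Section 3]{CX} for this formulation.

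\begin{lemma}\label{kol}
If $u,w\in C(\overline{B_1})$ are plurisubharmonic, agree on $\partial B_1$, and have Monge--Amp\`ere densities $F_1,F_2\in L^2$, then $\|u-w\|_{L^\infty}\le C\|F_1-F_2\|_{L^2}^{1/n}$.
\end{lemma}

The second is Savin's small perturbation theorem \cite{S} for the complex Monge--Amp\`ere equation (cf.\ \cite[Section 2]{CX}).

\begin{lemma}\label{savin}
Let $w\in C(\overline{B_1})$ be plurisubharmonic with $\det H(w)=e^h$, where $h$ is smooth. If $\delta=\|w-|z|^2\|_{L^\infty}+\|h\|_{C^4}$ is small in terms of $n$, then $w$ is smooth in $B_{1/2}$ and $\|w-|z|^2\|_{C^3(B_{1/2})}\le C(n)\delta$.
\end{lemma}

To obtain this form, use the implicit function theorem to find a solution $w_0$ of the same equation with $\|w_0-|z|^2\|_{C^{5,1/2}}\le C\delta$. Then apply Savin's theorem, followed by the linear Schauder estimates, to $w-w_0$.

The third is Trudinger's local bound \cite[Theorem 3.1]{T}. See also \cite[Theorem 2]{BS}.

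\begin{lemma}\label{trud}
Let $\mathbb A$ be a positive symmetric matrix field on $B_{2r}\subset\mathbb R^{2n}$ such that the averages of $|\mathbb A|^q$ and $|\mathbb A^{-1}|^q$ are at most $2^q$. If $w\in W^{1,q}(B_{2r})$ and $\dv(\mathbb A\nabla w)\ge0$ weakly, then
$$\sup_{B_r}w\le C(n)\,r^{-2n}\int_{B_{2r}}|w| .$$
\end{lemma}

\subsection{Rescaling}

Fix a smooth radial function $\chi\ge0$, supported in $B_{1/8}$, with integral one. Put
$$M_r(v)=\int H(v)(r\zeta)\,\chi(\zeta)\,d\zeta .$$
Integration by parts gives $|M_r(v)|\le Cr^{-2}\sup_{B_{r/8}}|v|$. If $v$ is harmonic, then $M_r(v)$ is independent of $r$.

Given $u\in\cN(\delta)$, let $T$ be the positive linear map which pulls the Hermitian form $M_\rho(u)$ back to the Euclidean one. A \emph{rescaling} of $u$ is a function
$$u'(\zeta)=\rho^{-2}(u-P)(\rho T\zeta),$$
where $P$ is a pluriharmonic polynomial.

\begin{prop}\label{step}
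There are $\rho\in(0,1/10)$ and $C_0,\delta_0>0$ such that the following hold whenever $C_0\e\le\delta\le\delta_0$ and $u\in\cN(\delta)$.
\begin{enumerate}
\item $|M_\rho(u)-I|\le C\delta$, and some rescaling $u'$ belongs to $\cN(\delta/2)$.
\item The function $u$ is smooth on $B_{1/2}\setminus D$, and there the eigenvalues $\lambda_i$ of $H(u)$ satisfy
\begin{equation}\label{eig}
|\log\lambda_i|\le C\delta\,(1+|\log d_D|).
\end{equation}
\item $\Delta u=n+\e\psi+h+Q$ as distributions on $B_{1/2}$, with $\|Q\|_{L^q(B_{1/2})}\le C\delta^2$.
\end{enumerate}
\end{prop}

\begin{proof}
Say that a statement holds \emph{with exponent} $\theta\in(0,1]$ if it holds for $C'\e^\theta\le\delta\le\delta'$, with some constants $C',\delta'>0$. We begin with $\theta=1/n$ and then increase $\theta$.

\smallskip
{\it Step 1.} Suppose that there is $w\in C^3(B_{1/4})$ with
\begin{equation}\label{comp}
\begin{gathered}
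\|w-|z|^2\|_{C^3(B_{1/4})}\le C_1\delta,\qquad |\log\det H(w)(0)-h(0)|\le C_1\delta^2,\\
\|u-w\|_{L^\infty(B_{1/4})}\le\rho^3\delta .
\end{gathered}
\end{equation}
Here $C_1=C_1(n)$ is the constant supplied by Steps 2 and 4. We show that (1) follows.

Let $P$ be the pluriharmonic part of the second order Taylor polynomial of $w$ at $0$. On $B_{2\rho}$,
$$u=P+\sum w_{i\bar j}(0)z_i\overline{z_j}+O(\rho^3\delta).$$
Hence $M_\rho(u)=H(w)(0)+O(\rho\delta)$, and $u'=|\zeta|^2+O(\rho\delta)$ on $B_1$. Write $a_j(\rho T\zeta)=t_ja_j'(\zeta)$ with $a_j'$ normalized and $\rho/2\le t_j\le1$. The smooth term in the equation for $u'$ is
$$h'=h(\rho T\,\cdot)-\log\det M_\rho(u)+\e\sum b_j\log t_j^2 ,$$
so $\|h'\|_{C^4}\le C(\rho\delta+\delta^2+\e|\log\rho|)$. These constants do not depend on $\rho$. We now fix $\rho$ small, once and for all. Then $u'\in\cN(\delta/2)$ provided $\delta$ and $\e/\delta$ are small.

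\smallskip
{\it Step 2.} Statement (1) holds with exponent $1/n$. Indeed, let $w$ solve $\det H(w)=e^h$ in $B_1$ with $w=u$ on $\partial B_1$ \cite{BT}. Lemma \ref{kol} and (F1) give $|u-w|\le C\e^{1/n}\le\rho^3\delta$. Lemma \ref{savin} then gives \eqref{comp}.

\smallskip
{\it Step 3.} If (1) holds with exponent $\theta$, then so do (2) and (3). For $x\in B_{1/2}$, recenter by (F3) and iterate (1). This gives functions
\begin{equation}\label{iter}
u_k=r_k^{-2}(u-P_k)\circ\Lambda_k\in\cN(C\delta),\qquad \Lambda_k\zeta=x+r_kT_k\zeta,
\end{equation}
where $r_k=\rho^k/2$, the $P_k$ are pluriharmonic, and
\begin{equation}\label{Tk}
\|T_k\|,\ \|T_k^{-1}\|\le e^{C\delta k}\le r_k^{-\eta}.
\end{equation}
If $x\notin D$, then $\Lambda_k(B_2)$ misses $D$ for some $k\le C(1+|\log d_D(x)|)$. By (F2) and Lemma \ref{savin}, $u_k$ is smooth near $0$ and $H(u_k)(0)=I+O(\delta)$. Together with \eqref{Tk}, this proves (2).

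Off $D$, the identity in (3) holds with $Q=\sum(\lambda_i-1-\log\lambda_i)$. By \eqref{eig},
$$0\le Q\le C\delta^2(1+|\log d_D|)^2d_D^{-\eta},$$
which gives the $L^q$ bound for small $\delta$. The Laplacian of a bounded subharmonic function does not charge the polar set $D$. So the identity holds on all of $B_{1/2}$.

\smallskip
{\it Step 4.} If (3) holds with exponent $\theta$ and constant $C'$, then (1) holds with exponent $\theta'=\min\{1,2\theta\}$. To see this, apply (3) with $\bar\delta=\max\{\delta,C'\e^\theta\}$ in place of $\delta$. Solve $\Delta v=\e\psi+Q$ in $B_{1/2}$ with zero boundary values. Then
$$|v|\le C(\e+\bar\delta^2)\le\rho^3\delta$$
if $\delta$ and $\e^{\theta'}/\delta$ are small. The function $w=u-v$ satisfies $\Delta(w-|z|^2)=h$ and $|w-|z|^2|\le2\delta$. Interior estimates for the Laplacian give the first inequality of \eqref{comp}. The second follows from $\log\det H(w)=\Delta w-n+O(\delta^2)$.

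\smallskip
After finitely many repetitions of Steps 3 and 4 we reach $\theta=1$.
\end{proof}

\subsection{Proof of Theorem \ref{flow}}\label{pfflow}

As $\e\to0$, the densities in \eqref{yau} tend to $1$ in $L^2$. By the stability theorem of \cite{K2}, the solutions $\varphi$, normalized by $\sup\varphi=0$, tend to $0$ uniformly.

Put $g_0=\omega_0(p)$ and write $z=r_0T_0\zeta$, where $T_0$ is a $g_0$-unitary frame. Choose first $r_0$ and then $\e$ small. In the coordinates $\zeta$, the form $r_0^{-2}\omega_\e$ then has a potential $u_0\in\cN(\delta)$. Its functions $a_j$ are linear if $p\in D_j$, and equal to $1$ otherwise. We omit the latter from all sums.

Let $u_k$ be the successive rescalings of $u_0$. By Proposition \ref{step},
$$u_k\in\cN(\delta_k),\qquad \delta_k=\max\{2^{-k}\delta,C_0\e\}.$$
The function $u_k$ is a potential for $r_k^{-2}\omega_\e$ in coordinates $z=r_kT_k\zeta$. Let $g_k$ be the inner product for which $T_k$ is unitary. By construction,
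$$g_{k+1}=\int\omega_\e(r_{k+1}T_k\zeta)\,\chi(\zeta)\,d\zeta ,$$
where $\omega_\e$ is viewed as a matrix valued function of $z$. Since $\chi$ is radial, this formula does not depend on the choice of $g_k$-unitary frame. This proves (3) by induction.

The smooth term $h_k$ of $u_k$ is a rescaling of $h_0$ plus a constant, so its oscillation is at most $C2^{-k}$. Choose $k_0\le C|\log\e|$ so that, for $k\ge k_0-1$, we have $\delta_k=C_0\e$ and $|h_k-h_k(0)|\le\e^2$. Then (1) holds. Moreover $\sum_{k<k_0}\delta_k\le3\delta$ for small $\e$, which gives the first inequality of (2).

Let $k\ge k_0$. In the coordinates of $u_k$, the second inequality of (2) reads
\begin{equation}\label{goal}
M_\rho(u_k)=I-\tau\sum b_j\,a_j\otimes\overline{a_j}+O(\e^2),
\end{equation}
where the $a_j$ are now unit linear forms. Let $T=I+O(\e)$ be the map used to pass from $u_{k-1}$ to $u_k$. Its definition says that
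$$I=\int H(u_k)(\zeta)\,\chi(T\zeta)\,|\det T|^2\,d\zeta .$$
This weight has integral one and differs from $\chi$ by $O(\e)$ in $C^2$. Since $u_k-|\zeta|^2=O(\e)$, integration by parts yields
\begin{equation}\label{M1}
M_1(u_k)=I+O(\e^2).
\end{equation}

Next let $v_j=|a_j|^2(\log|a_j|^2-2)$. Then $H(v_j)=\log|a_j|^2\;a_j\otimes\overline{a_j}$, and hence
$$\Delta v_j=\log|a_j|^2,\qquad M_\rho(v_j)-M_1(v_j)=\log\rho^2\;a_j\otimes\overline{a_j}.$$
By Proposition \ref{step}(3), the function
$$v=u_k-\big(1+h_k(0)/n\big)|\zeta|^2-\e\sum b_jv_j$$
satisfies $\|\Delta v\|_{L^q(B_{1/2})}\le C\e^2$. It is therefore uniformly within $C\e^2$ of a harmonic function on $B_{1/2}$, and $M_\rho(v)-M_1(v)=O(\e^2)$. With \eqref{M1}, this proves \eqref{goal}. \qed

\section{Tangential estimates and distance estimates}\label{tang}

Throughout this section $\delta$ is sufficiently small and $C_0\e\le\delta$.

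\subsection{Tangential estimates}

Let $L=\sum u^{i\bar j}\partial_i\partial_{\bar j}$ on $B_{1/2}\setminus D$. This operator annihilates affine functions. We use that fact in an argument of Cordes--Nirenberg type.

\begin{lemma}\label{flat}
There are $\delta_1>0$ and $\vartheta=\rho^N$, $N\in\mathbb N$, with the following property. Let $u\in\cN(\delta_1)$ with $C_0\e\le\delta_1$. Suppose that $w\in W^{1,q}(B_{1/2})$ is real and smooth off $D$, with $|w|\le1$ and $|Lw|\le\delta_1$. Then $|w-l|\le\vartheta^{3/2}$ on $B_\vartheta$ for some real affine function $l$.
\end{lemma}

\begin{proof}
Put $F=\det H(u)$. Since the metric is K\"ahler,
$$4F\,Lw=\dv(\mathbb A\nabla w)$$
off $D$, where $\mathbb A$ is real symmetric with eigenvalues $F/\lambda_i$. By \eqref{eig}, $\|\mathbb A^{\pm1}-I\|_{L^q(B_{1/2})}\le C\delta_1$. The identity holds weakly across $D$, because $\mathbb A\nabla w\in L^4$ and there are cutoff functions for $D$ whose gradients tend to $0$ in $L^{4/3}$. The same applies to $u$ and to affine functions in place of $w$.

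The Caccioppoli and H\"older inequalities give $\|\nabla w\|_{L^{3/2}(B_{2/5})}\le C$. Hence $\|(I-\mathbb A)\nabla w\|_{L^{5/4}(B_{2/5})}\le C\delta_1$. From
$$4\Delta w=\dv\big((I-\mathbb A)\nabla w\big)+4F\,Lw$$
we see that $w$ is within $C\delta_1$ of a harmonic function in $L^1(B_{2/5})$. Let $l$ be the first order Taylor polynomial of that function at $0$. The average of $|w-l|$ over $B_{2\vartheta}$ is at most $C(\vartheta^2+\vartheta^{-2n}\delta_1)$.

Since $Lu=n$, the functions $\pm(w-l)+\delta_1u$ are subsolutions. If $\delta_1$ is small in terms of $\vartheta$, Lemma \ref{trud} applies on $B_{2\vartheta}$ and gives
$$\sup_{B_\vartheta}|w-l|\le C(\vartheta^2+\vartheta^{-2n}\delta_1).$$
It remains to choose first $\vartheta$ and then $\delta_1$ small.
\end{proof}

\begin{prop}\label{mixed}
Let $u\in\cN(\delta)$, and let $v$ be a unit vector parallel to all the hyperplanes $\{a_j=0\}$. Then
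$$\big\|(H(u)-I)(\cdot,v)\big\|_{C^{0,1/4}(B_{1/8})}\le C\delta .$$
\end{prop}

\begin{proof}
Let $w$ be the real derivative of $u-|z|^2$ in the direction $v$ or $\sqrt{-1}\,v$. By Proposition \ref{step}(3) and the $L^q$ estimate for the Laplacian, $w\in W^{1,q}(B_{5/12})$ and $|w|\le C\delta$ there. Since $\psi$ is constant in these directions, differentiating the equation gives $|Lw|\le C\delta$ off $D$.

Fix $x\in B_{1/6}$ and consider the functions \eqref{iter}. Put $m_0=C\delta/\delta_1$. We claim that there are affine functions $l_k$ with
\begin{equation}\label{lk}
|w-l_k|\le m_0\vartheta^{3k/2}\quad\text{on }\Lambda_{kN}(B_{1/2}).
\end{equation}
For $k=0$ take $l_0=0$. Given \eqref{lk}, the function $m_0^{-1}\vartheta^{-3k/2}(w-l_k)\circ\Lambda_{kN}$ is bounded by $1$. Its image under the operator $L$ of $u_{kN}$ is bounded by $\vartheta^{k/2}\delta_1$. For small $\delta$ we have $\Lambda_{(k+1)N}(B_{1/2})\subset\Lambda_{kN}(B_\vartheta)$. So Lemma \ref{flat} gives \eqref{lk} for $k+1$.

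By \eqref{Tk}, the set in \eqref{lk} contains the ball of radius $C^{-1}\vartheta^{k(1+\eta)}$ about $x$. Thus on every small ball $B(x,r)$, the function $w$ is within $C\delta r^{5/4}$ of an affine function. Campanato's characterization of H\"older spaces gives $\|w\|_{C^{1,1/4}(B_{1/8})}\le C\delta$.
\end{proof}

\begin{corr}\label{proj}
Let $u\in\cN(\delta)$, $x\in B_{1/8}$ and $0<s\le1/4$. Let $Z$ be a complex linear subspace parallel to every hyperplane $\{a_j=0\}$ that meets $B(x,2s)$. Let $\pi(z):\C^n\to Z$ be the orthogonal projection with respect to $H(u)(z)$. Then on $\overline{B(x,s)}\setminus D$,
$$|\pi|\le Cs^{-\eta},\qquad [\pi]_{C^{0,1/4}}\le Cs^{-1/4-\eta},\qquad |\pi v|\le Cs^{-\eta}|v|_\omega\quad(v\in\C^n).$$
\end{corr}

\begin{proof}
Center \eqref{iter} at $z\in\overline{B(x,s)}$, and take the first $k$ with $\Lambda_k(B_2)\subset B(z,s)$. Then $r_k\ge C^{-1}s^{1+\eta}$ and $\|T_k^{\pm1}\|\le Cs^{-\eta}$. By (F2) we may discard from the equation of $u_k$ all hyperplanes which miss $B(x,2s)$. Proposition \ref{mixed} then applies to every unit vector of $T_k^{-1}Z$. So on $B_{1/8}$ we have $H(u_k)\ge1/2$ on $T_k^{-1}Z$, and the projection onto this subspace is bounded in $C^{0,1/4}$.

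Returning to the original coordinates gives the three estimates on $B(z,C^{-1}s^{1+\eta})$. For points farther apart than this radius, the H\"older estimate follows from the bound on $|\pi|$.
\end{proof}

\subsection{Distance estimates}

Suppose now that all the hyperplanes pass through $0$. A \emph{flat} is an intersection of some of them, and $\C^n$ counts as a flat. Let $C_\cA\ge1$ be a constant such that, for every nonempty subfamily $\{H_j\}$ with intersection $Z$,
\begin{equation}\label{nondeg}
\dist(z,Z)\le C_\cA\max_j\dist(z,H_j)\qquad(z\in\C^n).
\end{equation}
For a piecewise smooth curve $\gamma$, let $|\gamma|$ be its $\omega$-length and $\diam\gamma$ its Euclidean diameter.

\begin{prop}\label{distance}
Let $u\in\cN(\delta)$, with all hyperplanes passing through $0$.
\begin{enumerate}
\item Any $z,z'\in B_{1/8}\setminus D$ are joined in $B_{1/2}\setminus D$ by a curve with $|\gamma|\le C|z-z'|^{1-\eta}$.
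\item Every curve in $B_{1/8}\setminus D$ satisfies $\diam\gamma\le C'|\gamma|^{1-\eta}$. Here $C'$ depends also on $C_\cA$, but $\eta$ does not.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Put $R=|z-z'|$. Join $z$ and $z'$ by segments to a point chosen uniformly in $B(z,R)$. Almost every such path misses $D$. The average of $d_D^{-\eta}$ over any ball of radius $tR$, $0<t\le1$, is at most $C(tR)^{-\eta}$. By \eqref{eig}, the mean length of the path is at most $CR^{1-\eta}$.

(2) We may assume $|\gamma|\le1$, and we let constants depend on $C_\cA$. Call $\gamma$ \emph{adapted} to a flat $Z$ if every hyperplane within distance $2\diam\gamma$ of $\gamma$ contains $Z$. This property passes to subarcs, and every curve is adapted to the smallest flat. We prove the estimate for curves adapted to $Z$, by descending induction on $\dim Z$. Parametrize $\gamma$ by $\omega$-arclength. Write $\gamma=x+y$ according to the Euclidean splitting $Z\oplus Z^\perp$.

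\smallskip
{\it Step 1.} We claim that, for some $\kappa_1\in[1-C\delta,1)$,
\begin{equation}\label{yhol}
|y(t)-y(t')|\le C|t-t'|^{\kappa_1}.
\end{equation}
This is trivial if $Z=\C^n$. Otherwise put $R=|y(t)-y(t')|$ and assume $R>0$. One endpoint $z$ of $\gamma|_{[t,t']}$ satisfies $\dist(z,Z)\ge R/2$. Take a subarc of $\gamma|_{[t,t']}$ which starts at $z$ and has diameter $R/(7C_\cA)$. The hyperplanes within twice this distance of the subarc contain $Z$, and they lie within $3R/(7C_\cA)$ of $z$. By \eqref{nondeg}, their intersection is strictly larger than $Z$. The induction hypothesis applies to this subarc and gives \eqref{yhol}.

\smallskip
{\it Step 2.} Let $\eta$ be the exponent in Corollary \ref{proj}, and put $\kappa_2=\kappa_1/(1+\eta)$. Choose a subarc which maximizes $\diam\gamma'/|\gamma'|^{\kappa_2}$. It exists because $\gamma$ is piecewise smooth and $\kappa_2<1$. Let $R$ be its diameter and $S$ its length. It suffices to show that $R\le CS^{\kappa_2}$.

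On this subarc, maximality gives $|\gamma(t)-\gamma(t')|\le R\,(|t-t'|/S)^{\kappa_2}$. Corollary \ref{proj} with $s=R$ therefore yields
$$|\pi(\gamma)\dot\gamma|\le CR^{-\eta},\qquad \sup|\pi\circ\gamma|+S^{\kappa_2/4}\,[\pi\circ\gamma]_{C^{0,\kappa_2/4}}\le CR^{-\eta}.$$
For small $\delta$ we have $\kappa_1+\kappa_2/4>1$. Young's inequality \cite{Yo} states that, on an interval of length at most $S$,
$$\Big|\int\phi\,dy\Big|\le C\big(\sup|\phi|+S^{\alpha}[\phi]_{C^{0,\alpha}}\big)\,S^{\alpha'}[y]_{C^{0,\alpha'}}\qquad\text{if }\alpha+\alpha'>1 .$$
With \eqref{yhol}, it gives $|\int\pi(\gamma)\,dy|\le CR^{-\eta}S^{\kappa_1}$ on every subinterval. Since $\pi$ is the identity on $Z$,
$$\dot x=\pi(\gamma)\dot\gamma-\pi(\gamma)\dot y .$$
Integrating this and using \eqref{yhol} once more, we obtain $R\le CR^{-\eta}S^{\kappa_1}$. This is the required inequality. The induction has at most $n+1$ stages, so the final exponent is at least $1-C\delta$.
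\end{proof}

\subsection{Proof of Theorem \ref{holder}}

Choose $\delta$ so that $1-\eta\ge\kappa$ in Proposition \ref{distance}. By Section \ref{pfflow}, each $p\in X$ is the center of a chart in which a multiple of $\omega_\e$ has a potential in $\cN(\delta)$ for all small $\e$, with all hyperplanes through $0$. Finitely many of the corresponding balls $B_{1/16}$ cover $X$. Smoothness follows from Proposition \ref{step}(2), and the upper bound from Proposition \ref{distance}(1). Any curve from $z$ to $z'$ has a subarc of diameter at least $C^{-1}d_{\omega_0}(z,z')$ inside one of the balls $B_{1/8}$. So the lower bound follows from Proposition \ref{distance}(2). \qed

\section{Oscillating tangent cones}\label{example}

\subsection{The arrangement}

We use coordinates $x_1,x_2,x_3,y_1,y_2,w_1,\dots,w_{n-5}$ on $\C^n$. Let $K\ge3$ be an integer, to be fixed in Lemma \ref{trap}. Let $\cA$ be the arrangement defined by the following eleven weighted linear forms:
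$$\begin{array}{c|cccccc}
\ell_j& x_1&\ x_2,\ x_3\ &\ x_1\pm x_2,\ x_1\pm x_3\ &\ y_1\ &y_2&\ y_1\pm y_2\\ \hline
b_j&11/20&3/20&1/10&K&K-1&-K
\end{array}$$
Let $\Gamma$ be the finite group generated by the exchange of $x_2$ and $x_3$ and by the individual sign changes of $x_2,x_3,y_2$ and the $w_i$. It preserves the weighted arrangement. Let $G$ be the group which multiplies $(x_1,x_2,x_3)$, $(y_1,y_2)$ and each $w_i$ by independent nonzero complex numbers. It preserves every hyperplane, so the field $V$ in \eqref{V} is $G$-equivariant.

A $\Gamma$-invariant inner product has the form
\begin{align*}
g={}&\mu_1|x_1|^2+2\,\mathrm{Re}(\nu x_1\overline{y_1})+\mu_2|y_1|^2\\
&+\mu_1'(|x_2|^2+|x_3|^2)+\mu_2'|y_2|^2+\sum\mu_i''|w_i|^2 .
\end{align*}
Put $c=|\nu|^2/(\mu_1\mu_2)$. As linear forms, $x_1,y_1,x_2,y_2$ have squared norms
$$N_1=\frac1{\mu_1(1-c)},\quad N_2=\frac1{\mu_2(1-c)},\quad N_1'=\frac1{\mu_1'},\quad N_2'=\frac1{\mu_2'}.$$
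Let $s_i=\log(N_i/N_i')$ and $\theta_i=N_i/(N_i+N_i')=(1+\tanh(s_i/2))/2$. The triple
$$\Theta(g)=(c,s_1,s_2)$$
determines $g$ modulo $G$.

For any arrangement in a Hermitian space, we call the numbers $|\langle\ell_i,\ell_j\rangle|^2/(|\ell_i|^2|\ell_j|^2)$ its \emph{angle invariants}. Those of the pairs $(x_1,y_1)$, $(x_1,x_1+x_2)$ and $(y_1,y_1+y_2)$ are $c$, $\theta_1$ and $\theta_2$.

\begin{lemma}\label{ode}
Put
$$A_1=\tfrac34+\tfrac15\tanh(s_1/2),\qquad A_2=-K\tanh(s_2/2).$$
On $\Gamma$-invariant inner products, the flow $\dot g=V(g)$ induces the flow $\dot\Theta=W(\Theta)$ given by
\begin{equation}\label{W}
\begin{aligned}
\dot c&=c(1-c)(A_1+A_2),\\
\dot s_1&=\tfrac32A_1+cA_2-\tfrac58,\\
\dot s_2&=2A_2+cA_1+1 .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
The off-diagonal terms of \eqref{V} cancel in pairs, so $\dot\nu=0$. Note that $A_1=\frac{11}{20}+\frac25\theta_1$ and $A_2=K-2K\theta_2$. The diagonal terms give
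$$\frac{\dot\mu_i}{\mu_i}=-(1-c)A_i,$$
$$\frac{\dot\mu_1'}{\mu_1'}=-\frac3{20}-\frac{1-\theta_1}5=\frac{A_1}2-\frac58,\qquad
\frac{\dot\mu_2'}{\mu_2'}=1-K+2K(1-\theta_2)=A_2+1 .$$
The equation for $c$ follows at once. It implies $\dot N_1/N_1=A_1+cA_2$ and $\dot N_2/N_2=A_2+cA_1$. Since $\dot s_i=\dot N_i/N_i+\dot\mu_i'/\mu_i'$, we obtain the other two equations.
\end{proof}

\subsection{A trapping region without rest points}

\begin{lemma}\label{trap}
For large $K$ there is a compact set $\cR\subset(0,1)\times\mathbb R^2$ with nonempty interior on which $W$ has no zero. It is defined by finitely many smooth inequalities $\phi_i\le0$, and $d\phi_i(W)<0$ on $\cR\cap\{\phi_i=0\}$.
\end{lemma}

\begin{proof}
Put $\alpha=1/(2-c)\in(1/2,1)$ and $e=2A_2+cA_1+1$. Eliminating $A_2$ from the first two equations of \eqref{W} gives
\begin{equation}\label{planar}
\begin{aligned}
\dot\alpha&=k_1(A_1-\alpha)+\alpha k_1e, &\qquad k_1&=\tfrac12\alpha c(1-c),\\
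\dot s_1&=k_2(A_1-\alpha)-\tfrac12\big(\alpha-\tfrac34\big)+\tfrac12ce, & k_2&=\tfrac12(3-c^2).
\end{aligned}
\end{equation}

{\it Step 1.} Consider the planar system obtained by setting $e=0$. It does not involve $K$. Its only rest point is $(\alpha,s_1)=(3/4,0)$. There $c=2/3$, $k_1=1/12$ and $k_2=23/18$, and the linearization is
$$\begin{pmatrix}-1/12&1/120\\-16/9&23/180\end{pmatrix}.$$
This matrix has trace $2/45$ and determinant $1/240$, so both eigenvalues have positive real part. Hence there is a positive definite quadratic form $\mathcal Q$ in $(\alpha-3/4,s_1)$ with $\dot{\mathcal Q}>0$ on a small ellipse $\{\mathcal Q=\mathcal Q_0\}$.

Since $|A_1-3/4|<0.2$, the field points strictly into the strip $|\alpha-3/4|\le0.22$. On this strip define
$$J=s_1-\int_{3/4}^\alpha\frac{k_2+1/2}{k_1}\,d\alpha .$$
Then $J-s_1$ is bounded, and
$$\dot J=-\tfrac12\big(A_1-\tfrac34\big)=-\tfrac1{10}\tanh(s_1/2).$$
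So for large $J_0$ the planar field points strictly inward along every side of the compact annular region
$$\cR_0=\{|\alpha-3/4|\le0.22,\ |J|\le J_0,\ \mathcal Q\ge\mathcal Q_0\}.$$
The same remains true for \eqref{planar} when $|e|\le e_0$, for some $e_0\in(0,1)$ independent of $K$.

\smallskip
{\it Step 2.} Let $\cR=\{(\alpha,s_1)\in\cR_0,\ |e|\le e_0\}$. On $\cR$ we have $|A_2|\le3/2$, so $|\tanh(s_2/2)|\le1/2$. Thus $\cR$ is compact. It has nonempty interior, because $e=0$ can be solved for $s_2$. Moreover $\dot c$ and $\dot s_1$ are bounded on $\cR$ independently of $K$. Since $\dot s_2=e$,
$$\dot e=-K\big(1-\tanh^2(s_2/2)\big)e+O(1),$$
with $O(1)$ independent of $K$. For large $K$, the field therefore points strictly inward on $|e|=e_0$. A zero of $W$ has $e=0$ and $(\alpha,s_1)=(3/4,0)$, so it does not lie in $\cR$.
\end{proof}

From now on $K$ and $\cR$ are fixed. Constants may depend on them, but not on $\e$.

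\subsection{The metric}

Write $E=\C/(\mathbb Z+\mathbb Z\tau_E)$, with Weierstrass function $\wp$. The forms $\ell_j$ define homomorphisms from $X=E^n$ to $E$. Since $20b_j\in\mathbb Z$,
$$f=\prod_j\big(\wp(\ell_j)-\wp(1/2)\big)^{-20b_j}$$
is a meromorphic function on $X$. It is $\Gamma$-invariant because $\wp$ is even. Let $\omega_0$ be any flat $\Gamma$-invariant K\"ahler metric such that $\Theta(\omega_0)$ lies in the interior of $\cR$.

Put $\e=40\beta$. The function $\wp-\wp(1/2)$ has a double pole at $0$ and a double zero at $1/2$. So the equation in Theorem \ref{main} is of the form \eqref{yau}, with angles $2\pi(1+\e b_j)$ along $\{\ell_j=0\}$ and $2\pi(1-\e b_j)$ along $\{\ell_j=1/2\}$. These hypersurfaces are locally linear, and the ones through $0$ form the arrangement $\cA$.

By Theorem \ref{holder}, the solution $\omega$ is smooth off the divisor, and its completion $(X,d)$ is homeomorphic to $X$. It is Ricci-flat because $\log|f|$ is pluriharmonic. By uniqueness it is $\Gamma$-invariant.

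Apply Theorem \ref{flow} at $p=0$. The $g_k$ are $\Gamma$-invariant, so we can put $\Theta_k=\Theta(g_k)$.

\begin{lemma}\label{stay}
For small $\e$ and all $k\ge k_0$, we have $\Theta_k\in\cR$ and
\begin{equation}\label{euler}
\Theta_{k+1}=\Theta_k+\tau W(\Theta_k)+O(\e^2).
\end{equation}
\end{lemma}

\begin{proof}
If $\delta$ in Theorem \ref{flow} is small, then $\Theta_{k_0}\in\cR$. Suppose $\Theta_k\in\cR$. The set $\Theta^{-1}(\cR)$ is compact modulo $G$, and the recursion in Theorem \ref{flow}(2) is $G$-invariant. So \eqref{euler} holds with a uniform constant.

By compactness there is $c_0>0$ such that $d\phi_i(W)\le-c_0$ on $\cR\cap\{\phi_i\ge-c_0\}$. If $\phi_i(\Theta_k)\ge-c_0$, then $\phi_i$ decreases in this step when $\e$ is small. Otherwise it changes by $O(\e)$ and stays negative. Hence $\Theta_{k+1}\in\cR$.
\end{proof}

\subsection{Blow-ups}

Let $\Lambda_k=r_kT_k$ be the coordinate maps of Section \ref{pfflow}. Put
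$$\omega_k=r_k^{-2}\Lambda_k^*\omega,\qquad d_k=r_k^{-1}\Lambda_k^*d,\qquad \cA_k=\Lambda_k^{-1}\cA .$$
The Euclidean angle invariants of $\cA_k$ are those of $\cA$ with respect to $g_k$. By Lemma \ref{stay}, each $\cA_k$ with $k\ge k_0$ is the image of $\cA$ under an element of a fixed compact subset of $GL_n(\C)$. In particular, \eqref{nondeg} holds with a constant independent of $k$ and $\e$.

Given $R$, apply \eqref{eig} and Proposition \ref{distance} to $u_{k-j}\in\cN(C_0\e)$, with $j$ large in terms of $R$. Note that $\Lambda_{k-j}^{-1}\Lambda_k$ is $\rho^j$ times a product of $j$ matrices of the form $I+O(\e)$. We obtain a constant $C_R$, independent of $\e$, such that on $B_R$, for all large $k$,
\begin{equation}\label{bounds}
\begin{gathered}
C_R^{-1}|\zeta-\zeta'|^2\le d_k(\zeta,\zeta')\le C_R|\zeta-\zeta'|^{1/2},\\
|\log\lambda_i(\omega_k)|\le C_R\,\e+C\e\,|\log\dist(\cdot,\cA_k)| .
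\end{gathered}
\end{equation}
Also, the distance from $0$ to the complement of $\Lambda_{k-j}(B_{1/16})$ is at least $C^{-1}r_{k-j}$. After enlarging $C_R$, this gives
\begin{equation}\label{proper}
\{z\in X: d(0,z)\le Rr_k\}\subset\Lambda_k(B_{C_R}).
\end{equation}

Fix $\e$. Every sequence $k\to\infty$ has a subsequence along which $\cA_k$ converges to an arrangement $\cA_\infty=\bigcup\{a_j=0\}$ of eleven distinct hyperplanes, and $d_k$ converges locally uniformly to a metric $d_\infty$ on $\C^n$. By Lemma \ref{savin} and elliptic regularity, we may also assume that $\omega_k\to\omega_\infty$ smoothly off $\cA_\infty$. The volume density of $\omega_\infty$ is a constant multiple of $\prod|a_j|^{2\e b_j}$. We call $Y=(\C^n,d_\infty,0)$ a \emph{blow-up}.

The estimates \eqref{bounds} and \eqref{proper} pass to $Y$, and they show that $Y$ is the pointed Gromov--Hausdorff limit of $(X,r_k^{-1}d,0)$. Hence tangent cones exist, and each one is a constant rescaling of a blow-up. By \eqref{bounds}, short curves have small Euclidean diameter. So off $\cA_\infty$, the metric $d_\infty$ agrees locally with the Riemannian distance of $\omega_\infty$.

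\begin{lemma}\label{intrinsic}
For small $\e$, an isometry between two blow-ups maps the first arrangement onto the second.
\end{lemma}

\begin{proof}
Suppose that a point $z$ lying on exactly one hyperplane $\{a_j=0\}$ is mapped outside the second arrangement. Take circles of Euclidean radius $r\to0$ about $z$, normal to that hyperplane. By \eqref{bounds}, their lengths tend to $0$. The isometry is smooth near these circles by the Myers--Steenrod theorem. Their images shrink to a point in a smooth Riemannian manifold, so their holonomies tend to the identity.

On the other hand, the multivalued holomorphic form $\prod a_i^{\e b_i}\,d\zeta_1\wedge\dots\wedge d\zeta_n$ has constant norm, so it is parallel. The holonomy of each circle therefore has complex determinant $e^{\pm2\pi\sqrt{-1}\,\e b_j}\ne1$. This is a contradiction. Such points $z$ are dense in the arrangement, and the same argument applies to the inverse map.
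\end{proof}

\begin{lemma}\label{rigid}
Let $\gamma>0$. The following holds for all sufficiently small $\e$. If two blow-ups are isometric as pointed spaces, then every angle invariant of one arrangement is within $\gamma$ of an angle invariant of the other.
\end{lemma}

\begin{proof}
Suppose not, and take $\e_i\to0$ and pointed isometries $\Psi_i$ between blow-ups which violate the conclusion. After passing to a subsequence, the two arrangements converge to $\cA'$ and $\cA''$. The constants in \eqref{bounds} and \eqref{proper} are independent of $\e$. So we may assume that $\Psi_i$ and $\Psi_i^{-1}$ converge locally uniformly to a homeomorphism $\Psi$ of $\C^n$ and its inverse. By Lemma \ref{intrinsic}, $\Psi(\cA')=\cA''$.

Off the arrangements, both sequences of Riemannian metrics converge locally uniformly to the Euclidean metric, by \eqref{bounds}. Thus $\Psi$ is a local Euclidean isometry on the connected dense set $\C^n\setminus\cA'$. Since it fixes $0$, it is a real orthogonal map. It carries the hyperplanes of $\cA'$ to those of $\cA''$.

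The angle invariant of two hyperplanes is the squared operator norm of the product of the orthogonal projections onto their real normal planes. It is therefore preserved by $\Psi$. So $\cA'$ and $\cA''$ have the same set of angle invariants, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

It remains to prove (1) and (2). We claim that, for small $\e$, no blow-up $Y$ is isometric as a pointed space to all of its rescalings.

Let $Y$ be the limit along a sequence $k_i$. By a diagonal argument we may assume that for every $j\ge0$ the sequence $k_i+j$ defines a blow-up $Y_j$, and that $\Theta_{k_i+j}\to\Theta^j\in\cR$. The space $Y_j$ is isometric to $\rho^{-j}Y$, and the points $\Theta^j$ satisfy \eqref{euler}.

Since $W$ has no zero on the compact set $\cR$, there are $t_1,c_1>0$, independent of $\e$ and $Y$, such that
$$\big|\Theta^{\lfloor t_1/\tau\rfloor}-\Theta^0\big|=\big|t_1W(\Theta^0)+O(t_1^2+\e)\big|\ge c_1$$
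for small $\e$. Hence, as $j$ increases, one of the angle invariants $c,\theta_1,\theta_2$ of $Y_j$ crosses an interval of length $c_2$ in steps of size $O(\e)$. Here $c_2>0$ is again independent of $\e$ and $Y$.

The arrangement of $Y$ has at most $121$ angle invariants. Take $\gamma=c_2/500$. The $\gamma$-neighborhoods of these numbers cover less than half of the interval, so they leave a gap of length at least $c_2/244$. For small $\e$, an angle invariant of some $Y_j$ falls in this gap. By Lemma \ref{rigid}, this $Y_j$ is not isometric to $Y$. The claim is proved, and it carries over to every tangent cone.

Now let $Y$ be any tangent cone at $0$. Each rescaling $\lambda Y$ is again a tangent cone. The map $\lambda\mapsto\lambda Y$ is a continuous path in the metrizable space of isometry classes of pointed proper length spaces. By the claim it is not constant, so its image is uncountable. This proves (1).

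A metric cone based at its vertex is isometric to all of its rescalings, so $Y$ is not of this form. If $Y$ were a metric cone with some other vertex, then $\lambda Y$ would converge, as $\lambda\to0$, to the same cone based at that vertex. This limit would again be a tangent cone at $0$, which we have just excluded. This proves (2). \qed

\end{document}
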